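\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\wbar}{\overline w}
\newcommand{\Mbar}{\overline M}
\newcommand{\hv}{\widehat v}
\newcommand{\hr}{\widehat\rho}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\nnz}{nnz}

\title{Computing Lewis Weights in Input-Sparsity Time for Every $p$}
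\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For fixed $p<4$, Cohen and Peng showed that the $\ell_p$-Lewis weights of $A\in\R^{m\times n}$ can be approximated coordinatewise about as quickly as leverage scores can be sketched. For larger $p$, the recent algorithms with few rounds need leverage scores that are exact or accurate to $1/\sqrt n$, so sketching does not speed them up.

We close this gap. For every $p>2$, we compute $(1\pm\eps)$-approximations to all Lewis weights, or block Lewis weights, with $\widetilde O(p^8+p^6/\eps^2)$ linear system solves in matrices $A^\top DA$. For constant $\eps$ and polylogarithmic $p$, the running time is $\widetilde O(\nnz(A)+n^\omega)$, and it is nearly linear on graphs.

We also show that for $p>4$ no algorithm can achieve this by using approximate leverage scores as a black box. The worst-case condition number of Lewis weights under row rescaling is $n^{\alpha(p)}$, up to a logarithm, for an explicit exponent that vanishes for $p\le4$, is positive for $p>4$, and tends to $1/2$. Black-box accuracy $n^{-\alpha(p)}$ is necessary and, up to logarithms, sufficient. Our algorithm avoids this obstruction by iterating over the complex numbers, with sketches whose errors have logarithmically many vanishing moments.
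\end{abstract}

\section{Introduction}

Lewis weights measure the importance of the rows of a matrix in $\ell_p$ geometry, as leverage scores do in $\ell_2$. Much of the usefulness of leverage scores comes from their cost: all of them can be estimated to within $1\pm\eps$ by solving $O(\eps^{-2}\log m)$ linear systems \cite{SS11}. Cohen and Peng \cite{CP15} proved that Lewis weights are essentially as cheap when $p<4$.

For $p\ge4$, a sequence of papers has reduced the number of \emph{exact} leverage-score computations to $O(p\log(pm/\eps))$ \cite{FLPS22,GSZ26,Pad26}. But an exact computation takes $n$ linear solves, and the best guarantee with inexact scores asks for relative error $O(\eps/(p^2\sqrt n))$ \cite{Pad26}, at which a sketch costs at least as much. This leaves a basic question: \emph{Can Lewis weights be approximated for every $p$ with polylogarithmically many linear solves?} We show that they can, although for every $p>4$ they are polynomially unstable.

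\begin{definition}[Lewis weights \cite{Lew78,CP15,JLLS23}]\label{def:lw}
Let $A\in\R^{m\times n}$ have full column rank and no zero rows, let its rows be partitioned into blocks $A_{[1]},\dots,A_{[k]}$, and let $p>2$. The block $\ell_p$-Lewis weights form the unique $\wbar\in\R^k_{>0}$ with
\[
\wbar_i=\tau_{[i]}\bigl(\overline W^{1/2-1/p}A\bigr)\quad\text{for all }i\in[k].
\]
Here $\tau_{[i]}(B)=\Tr(B_{[i]}(B^\top B)^{-1}B_{[i]}^\top)$ is the block leverage score, and the diagonal matrix $\overline W$ repeats $\wbar_i$ on the rows of block $i$. Blocks of one row give the usual Lewis weights. A vector $\widehat w$ is an \emph{$\eps$-estimate} if $(1-\eps)\wbar_i\le\widehat w_i\le(1+\eps)\wbar_i$ for all $i$.
\end{definition}

\subsection{Our contribution}

\paragraph{(1) An input-sparsity-time algorithm.}
A \emph{solve} takes a positive diagonal matrix $D$ and $b\in\R^n$, and returns any $x$ with $\|x-H^{-1}b\|_H\le\frac14\|H^{-1}b\|_H$, where $H=A^\top DA$ and $\|x\|_H^2=x^*Hx$. The notation $\tO$ hides a fixed power of $\log(mp/(\eps\gamma))$, where $\gamma$ is the failure probability.

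\begin{theorem}[Lewis weights from few solves]\label{thm:main}
Let $p>2$ and $\eps,\gamma\in(0,1)$. With probability at least $1-\gamma$, Algorithm~\ref{alg} returns an $\eps$-estimate of the block Lewis weights of $A$. It uses
\[
\tO\bigl(p^8+p^6\eps^{-2}\bigr)\ \text{solves},
\]
which involve only $O(p^2\log(mp/\eps))$ different matrices, and $\tO(\nnz(A))$ further operations per solve.
\end{theorem}

\begin{corollary}\label{cor:time}
With probability at least $1-\gamma$, an $\eps$-estimate can be computed in time
\[
\tO\bigl((p^8+p^6\eps^{-2})(\nnz(A)+n^2)+p^2n^\omega\bigr),
\]
where $\omega$ is the matrix multiplication exponent. If $A$ is the incidence matrix of a connected weighted graph with $m$ edges, with one column deleted, the time is $\tO((p^8+p^6\eps^{-2})m)$.
\end{corollary}

To our knowledge, no such bounds were known for any $p>4$, even for $\eps=1/2$ and even for graphs.

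\paragraph{(2) The exact stability exponent.}
Our other results explain why $p=4$ was a barrier. For $a\in[0,1/2]$, define
\begin{equation}\label{eq:mu}
\mu(a):=\sup_{u>0}\left(\frac{\sinh((1-2a)u)}{\cosh u}\right)^2 .
\end{equation}
This function decreases continuously and strictly from $1$ to $0$. Set $\alpha(p):=0$ for $p\le4$. For $p>4$, let $\alpha(p)\in(0,1/2)$ be the solution of
\[
\mu(\alpha(p))=\frac2{p-2}.
\]
For example, $\alpha(18)=1/4$, and $\alpha(p)\to1/2$ as $p\to\infty$.

\begin{theorem}[Stability]\label{thm:stab}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $p>2$. Multiplying each block of $A$ by a factor in $[e^{-\delta},e^\delta]$ changes each $\log\wbar_i$ by at most $2p^2n^{\alpha(p)}\log(en)\,\delta$.
\item For each $p>4$ there are $c_p,C_p>0$ such that the following holds for infinitely many $n$. There is a matrix with $n$ columns and $O(n^2)$ rows for which multiplying the rows by suitable factors within $\exp(\pm C_pn^{-\alpha(p)})$ changes some row-wise $\log\wbar_i$ by at least $c_p$.
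\end{enumerate}
\end{theorem}

A \emph{$\delta$-accurate oracle} takes a positive diagonal $D$ and returns arbitrary numbers within factors $e^{\pm\delta}$ of the scores $\tau_{[i]}(DA)$.

\begin{theorem}[Black-box leverage scores]\label{thm:oracle}
Let $\ell:=2\log(10mp/\eps)$.
\begin{enumerate}[label=(\alph*)]
\item There is an absolute constant $c>0$ such that, for $p>2$, an $\eps$-estimate can be computed deterministically from $O(p^4\ell^3)$ calls to a $\delta$-accurate oracle with $\delta=c\,\eps\,n^{-\alpha(p)}/(p^5\ell^2)$.
\item For each $p>4$ there is $\eps_p>0$ such that, for infinitely many $n$, the following holds. No algorithm that accesses $A$ only through a $4C_pn^{-\alpha(p)}$-accurate oracle returns an $\eps_p$-estimate with probability above $1/2$ on every input, however many calls it makes.
\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on the scope of these results are in order.
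\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Theorem~\ref{thm:oracle} improves the exponent $1/2$ in \cite[Theorem~1.5]{Pad26} to the optimal one for each $p$, at the cost of worse factors of $p$ and $\ell$.
\item The dependence $\eps^{-2}$ in Theorem~\ref{thm:main} is that of leverage-score sketching. For very small $\eps$, the algorithm of \cite{Pad26} remains faster.
\item We work in exact real arithmetic, with Gaussian samples and elementary functions at unit cost. The powers of $p$ and of the logarithm are large and not optimized, and we make no claim of practicality.
\end{enumerate}
\end{remark}

\paragraph{Proof technique.}
We start from the damped iteration of Gribling, Sidford, and Zhang \cite{GSZ26}. Its linearization is nonexpansive in a Frobenius norm, and this persists, up to small errors, for nearby complex weights. A sketch with $K$ Gaussian vectors has a large error in that norm. However, the error is essentially an $\tO(K^{-1/2})$-Lipschitz function of the Gaussians, so its effect on each output coordinate should concentrate around its mean.

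The difficulty is the mean. A nonlinear iteration turns unbiased noise into a bias of order $1/K$, and Theorem~\ref{thm:stab} shows that a systematic error can be amplified by $n^{\alpha(p)}$. We therefore replace the average $\frac1K\sum_l$ in the sketch by $\sum_lc_l$, with complex weights satisfying
\[
\sum_lc_l=1,\qquad\sum_lc_l^j=0\quad(2\le j\le r),\qquad|c_l|\le5/K .
\]
Every homogeneous polynomial of degree $1,\dots,r$ in the error then has mean zero. Our key step, Lemma~\ref{lem:key}, deduces that the Taylor series of the entire future trajectory decays geometrically along the random error, up to order $r$. This holds even though the error lies far outside the ball on which worst-case bounds apply. With $r$ logarithmic, the remainder is negligible even after polynomial amplification.

\subsection{Prior work}

\paragraph{The regime $p<4$.}
The iteration of Cohen and Peng \cite{CP15} contracts coordinatewise multiplicative error. It therefore tolerates low-accuracy leverage scores and runs in input-sparsity time. They also show that the condition number under row rescaling is $O_p(1)$ in this regime.

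\paragraph{The regime $p\ge4$.}
Here the input-sparsity algorithm of \cite{CP15} has an additive term $n^{p/2+O(1)}$. Lee and Sidford \cite{LS19} use $\tO(p^2\sqrt n)$ leverage-score computations. Fazel, Lee, Padmanabhan, and Sidford \cite{FLPS22} reduced this to $\tO(p^3)$, Gribling, Sidford, and Zhang \cite{GSZ26} to $\tO(p^2)$, and Padmanabhan \cite{Pad26} to $\tO(p)$. The last bound amounts to $\tO(pn)$ solves, or $\tO(pmn^{\omega-1})$ time. The best upper bound we know on the condition number was $O_p(\sqrt n)$ \cite{CP15,FLPS22}, and we know of no earlier polynomial lower bound.

\paragraph{Weaker approximations.}
One-sided approximate solutions of the fixed-point equation can be computed from low-accuracy scores \cite{Lee16,CCLY19}. They suffice for row sampling, but need not be close to $\wbar$. For two-sided approximate solutions, \cite{AGS24,GSZ26} use $\tO(pn/\eps)$ calls of accuracy $O(\eps/(pn))$. An $\eps$-estimate is a two-sided $O(\eps)$-approximate solution for $\eps\le1/2$, so Theorem~\ref{thm:main} also computes these with $\tO(p^8+p^6\eps^{-2})$ solves.

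\paragraph{Borrowed tools.}
Lemma~\ref{lem:exact} is essentially from \cite{GSZ26}; we reprove it for blocks. Mixed $\ell_\infty$ and weighted $\ell_2$ norms are used in \cite{LS19}. Cancelling the bias of an analytic function with complex noise is an old idea in statistics \cite{Ste89}, and complex numbers with prescribed power sums are standard in approximation theory \cite{Dan08}. We claim neither device as new. What our setting requires in addition is a dimension-free bound on the Taylor coefficients of an unstable iteration.

\subsection{Applications}

\paragraph{Sensitivity estimation.}
The $\ell_p$ sensitivity of row $i$ lies between $\wbar_i$ and $n^{p/2-1}\wbar_i$ \cite{Pad26}. The lower bound needs the true weights. Corollary~\ref{cor:time} provides both bounds, for all rows, in input-sparsity time.

\paragraph{Regularized D-optimal design.}
The optimal regularized allocation is proportional to $\wbar_i^{1-2/p}$ \cite{CP15,Pad26}. We obtain every entry of it to relative error $O(\eps)$.

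\paragraph{Lewis barriers.}
The barrier of \cite{LS19} uses $p=\Theta(\log m)$. Theorem~\ref{thm:main} estimates its weights at any interior point with $\tO(\eps^{-2})$ solves and no warm start.

\subsection{Notation and preliminaries}

Set $q:=p/2$, $\beta:=q-1>0$, and $C_i:=A_{[i]}^\top A_{[i]}$. For $v\in\C^k$, the diagonal matrix $V$ repeats $v_i$ on block $i$, and
\[
G(v):=A^\top VA=\sum_iv_iC_i,\qquad\rho_i(v):=\Tr\bigl(C_iG(v)^{-1}\bigr).
\]
For positive $v$ we have $\tau_{[i]}(V^{1/2}A)=v_i\rho_i(v)$. Products, quotients, and powers of vectors are coordinatewise, and complex powers use the principal branch. The transpose $\top$ never conjugates. We write $\|X\|$, $\|X\|_F$, and $\|X\|_s$ for the operator, Frobenius, and Schatten norms, and $\|\cdot\|_{L^s}$ for moments. Finally, $\|b\|_w^2:=\sum_iw_i|b_i|^2$.

The strictly convex function $F(M):=-\log\det M+\frac1q\sum_i\Tr(C_iM)^q$ has a unique minimizer $\Mbar\succ0$. Comparing its optimality condition with Definition~\ref{def:lw} gives the standard characterization \cite{CP15}
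\begin{equation}\label{eq:opt}
\Mbar^{-1}=\sum_i\Tr(C_i\Mbar)^\beta C_i,\qquad\wbar_i=\Tr(C_i\Mbar)^q,\qquad\sum_i\wbar_i=n .
\end{equation}
The following fact is proved in Appendix~\ref{app}.

\begin{fact}\label{fact:U}
Let $U_i\succeq0$ be real matrices of trace one, let $w_i\ge0$, and suppose $\sum_iw_iU_i\preceq pI$.
\begin{enumerate}[label=(\alph*)]
\item For complex $X$ and $b$, we have $\sum_iw_i|\Tr(U_iX)|^2\le p\|X\|_F^2$ and $\|\sum_iw_ib_iU_i\|_F^2\le p\|b\|_w^2$.
\item For real symmetric $X$, real $b$, and $1<s<\infty$, we have $\|\sum_iw_ib_i\Tr(U_iX)U_i\|_s\le p\|b\|_\infty\|X\|_s$.
\end{enumerate}
\end{fact}

\section{Algorithm and analysis}

With $\ell=2\log(10mp/\eps)$, Algorithm~\ref{alg} uses the parameters
\begin{equation}\label{eq:par}
\eta=\frac1{4p^2},\quad T=\Bigl\lceil\frac\ell\eta\Bigr\rceil,\quad\theta=\frac1{10\sqrt T},\quad\Delta=\frac{\min\{\theta,\eps/4\}}p,\quad r=\Bigl\lceil C\log\frac{mp}{\eps\gamma}\Bigr\rceil,
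\end{equation}
where $C$ is a large absolute constant. The sketch size $K$ is the least multiple of $r$ for which
\begin{equation}\label{eq:K}
\sigma:=\frac{60r}{\sqrt K}\le\frac{\Delta}{400r^2\sqrt{T+1}} .
\end{equation}
The algorithm reports failure if a step is undefined.

\begin{algorithm}[ht]
\caption{Fixed-point iteration with complex sketches}\label{alg}
\begin{algorithmic}[1]
\State Let $z_1,\dots,z_r$ be the roots, with multiplicity, of $\sum_{j=0}^r(-z)^j/j!$.
\State Let $c_1,\dots,c_K$ list each number $r/(Kz_a)$ exactly $K/r$ times. Set $\hv^{(0)}:=n\mathbf 1$.
\For{$t=0,1,\dots,T$}
\State Draw fresh independent real vectors $g_1,\dots,g_K\sim N(0,I_m)$.
\State Solve $G(\hv^{(t)})x_l=A^\top(\widehat V^{(t)})^{1/2}g_l$ for each $l$, as in Lemma~\ref{lem:impl}.
\State Set $\hr^{(t)}_i:=\sum_lc_l\,x_l^\top C_ix_l$ for all $i\in[k]$.
\State Set $\hv^{(t+1)}:=(1-\eta)\hv^{(t)}+\eta(\hr^{(t)})^\beta$.
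\EndFor
\State \Return $\widehat w_i:=|\hr_i^{(T)}|^{p/2}$ for all $i\in[k]$.
\end{algorithmic}
\end{algorithm}

Sections~\ref{sec:exact} and~\ref{sec:system} will be reused with other parameters. They assume only that $0<\eta\le1/(4p^2)$, $T=\lceil\ell/\eta\rceil$, $\theta\le1/10$, and $0<\Delta\le\min\{\theta,\eps/4\}/p$. We set $\eta':=\eta/(1-\eta)$ and $h:=\beta\eta'$, so that $hp\le2/15$.

\subsection{The exact iteration converges}\label{sec:exact}

We compare the algorithm with the real trajectory
\[
v^{(0)}:=n\mathbf 1,\qquad\rho^{(t)}:=\rho(v^{(t)}),\qquad v^{(t+1)}:=(1-\eta)v^{(t)}+\eta(\rho^{(t)})^\beta,
\]
which is never computed. Along it, define $G_t:=G(v^{(t)})$ and
\[
w^{(t)}:=(\rho^{(t)})^q,\qquad U_i^{(t)}:=\frac{G_t^{-1/2}C_iG_t^{-1/2}}{\rho_i^{(t)}},\qquad N_t:=\sum_iw_i^{(t)}U_i^{(t)} .
\]
Each $U_i^{(t)}$ is positive semidefinite with trace one, and $G_t^{-1/2}G_{t+1}G_t^{-1/2}=(1-\eta)(I+\eta'N_t)$. We drop the index $t$ when it is clear. The next lemma is proved in Appendix~\ref{app}.

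\begin{lemma}[cf.\ \cite{GSZ26}]\label{lem:exact}
We have $N_t\preceq pI$ for all $t$. Moreover, if $\hr\in\C^k$ satisfies $\|\hr/\rho^{(T)}-1\|_\infty\le\eps/(4p)$, then $|\hr|^q$ is an $\eps$-estimate.
\end{lemma}

\subsection{A noisy run solves a holomorphic system}\label{sec:system}

Let $\nu:=k(T+1)$. We consider the polydisc
\[
\cP:=\{y=(y^{(0)},\dots,y^{(T)})\in\C^\nu:\|y\|_\infty<\Delta\},
\]
and think of $y^{(t)}$ as the relative deviation of $\hr^{(t)}$ from $\rho^{(t)}$. For $y\in\cP$, define
\[
v^{(0)}(y):=v^{(0)},\qquad v^{(t+1)}(y):=(1-\eta)v^{(t)}(y)+\eta(\rho^{(t)})^\beta(1+y^{(t)})^\beta .
\]
If $|z|\le\Delta$ and $|c|\le p/2$, then $|(1+z)^c-1|\le p\Delta\le\theta$. By induction,
\begin{equation}\label{eq:close}
\|v^{(t)}(y)/v^{(t)}-1\|_\infty\le\theta .
\end{equation}
The matrix $(V^{(t)})^{1/2}AG_t^{-1/2}$ has orthonormal columns, so $G_t^{-1/2}G(v^{(t)}(y))G_t^{-1/2}$ is within $\theta$ of $I$ in operator norm. Its inverse $Q_t$ therefore satisfies
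\begin{equation}\label{eq:Q}
\|Q_t\|\le\tfrac{10}9,\qquad\|Q_t-I\|\le\tfrac{10}9\theta,\qquad\|Q_tXQ_t-X\|_s\le3\theta\|X\|_s\quad(s\ge1).
\end{equation}
Define the holomorphic map $\Psi:\cP\to\C^\nu$ by
\[
\Psi(y)^{(t)}_i:=1+y_i^{(t)}-\frac{\rho_i(v^{(t)}(y))}{\rho_i^{(t)}}=y_i^{(t)}-\Tr\bigl(U_i^{(t)}(Q_t-I)\bigr).
\]
Then $\Psi(0)=0$ and $\|\Psi\|_\infty\le1$ on $\cP$. Since $Q_t$ depends only on $y^{(0)},\dots,y^{(t-1)}$, the Jacobian of $\Psi$ is triangular with unit diagonal. Hence $\Lambda(y):=D\Psi(y)^{-1}$ is holomorphic on $\cP$.

Consider any run of the update in line~7 from $\hv^{(0)}=n\mathbf 1$, with arbitrary estimates $\hr^{(t)}$. Its \emph{error in round $t$} is
\[
\xi^{(t)}:=\bigl(\hr^{(t)}-\rho(\hv^{(t)})\bigr)/\rho^{(t)} .
\]

\begin{lemma}\label{lem:system}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Suppose $y\in\cP$ satisfies $\Psi(y)^{(j)}=\xi^{(j)}$ for all $j<t$. Then $\hv^{(t)}=v^{(t)}(y)$. If this holds with $t=T+1$, then $|\hr^{(T)}|^q$ is an $\eps$-estimate.
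\item Suppose $\|\Lambda\|_{\infty\to\infty}\le\Gamma$ on $\cP$. If $\|y\|_\infty+\Gamma\|f\|_\infty<\Delta$, there is $y'\in\cP$ with $\Psi(y')=\Psi(y)+f$ and $\|y'-y\|_\infty\le\Gamma\|f\|_\infty$. If $y$ and $f$ are real, the bound on $\Lambda$ is needed only at real points.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\hv^{(j)}=v^{(j)}(y)$, the equation $\Psi(y)^{(j)}=\xi^{(j)}$ says that $\hr^{(j)}=\rho^{(j)}(1+y^{(j)})$. This gives $\hv^{(j+1)}=v^{(j+1)}(y)$. Induction and Lemma~\ref{lem:exact} prove both claims.

(b) Solve $\dot y=\Lambda(y)f$ for unit time, starting at $y$. The speed is at most $\Gamma\|f\|_\infty$, so the solution stays in a compact subset of $\cP$. Along it, $\Psi$ has derivative $f$.
\end{proof}

We next compute $\dot y:=\Lambda(y)\xi$ for $\xi\in\C^\nu$. Let $\dot v^{(t)}$ be the derivative of $v^{(t)}(y)$ in direction $\dot y$, and set $X_t:=G_t^{-1/2}G(\dot v^{(t)})G_t^{-1/2}$. Then $X_0=0$, and differentiating the definitions gives
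\begin{equation}\label{eq:lin}
\dot y_i^{(t)}=\xi_i^{(t)}-\Tr(U_iQ_tX_tQ_t),\qquad X_{t+1}=R_t\Bigl(X_t+h\sum_iw_i\varphi_i\,\dot y_i^{(t)}U_i\Bigr)R_t^\top .
\end{equation}
Here $\varphi_i:=(1+y_i^{(t)})^{\beta-1}$ satisfies $|\varphi_i-1|\le\theta$. The real matrix $R_t:=\sqrt{1-\eta}\,G_{t+1}^{-1/2}G_t^{1/2}$ satisfies $R_t^\top R_t=(I+\eta'N_t)^{-1}\preceq I$.

\subsection{The linearized iteration does not amplify Frobenius error}

We now return to the parameters \eqref{eq:par}. Let $\mathcal V_t\subseteq\C^\nu$ be the subspace of vectors supported on round $t$. We identify it with $\C^k$ and give it the norm
\[
\|\xi\|_{(t)}:=\max\bigl\{\|\xi\|_\infty,\ p^{-1/2}\|\xi\|_{w^{(t)}}\bigr\}.
\]

\begin{lemma}\label{lem:frob}
For all $y\in\cP$ and $\xi\in\mathcal V_{t_0}$, we have $\|\Lambda(y)\xi\|_\infty\le\|\xi\|_{(t_0)}$. Consequently, $\|\Lambda\|_{\infty\to\infty}\le\Gamma:=(T+1)\sqrt n$ on $\cP$.
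\end{lemma}

\begin{proof}
In \eqref{eq:lin} we have $X_t=0$ for $t\le t_0$. Thus $\dot y$ vanishes before round $t_0$ and equals $\xi$ in that round. By Fact~\ref{fact:U}(a),
\[
\|X_{t_0+1}\|_F\le1.1\,hp\,\|\xi\|_{(t_0)}\le\tfrac16\|\xi\|_{(t_0)} .
\]
Fix $t>t_0$. Write $X=X_t$, $a_i=\Tr(U_iX)$, $b_i=\Tr(U_iQ_tXQ_t)$, and $Y=\sum_iw_i\varphi_ib_iU_i$. Then $\|X_{t+1}\|_F\le\|X-hY\|_F$. Since $|\varphi_i-1|\le0.1$,
\[
\operatorname{Re}\Tr(X^*Y)=\operatorname{Re}\sum_iw_i\varphi_ib_i\overline{a_i}\ge0.9\|b\|_w^2-1.1\|b\|_w\|a-b\|_w,\qquad\|Y\|_F^2\le1.21\,p\|b\|_w^2 .
\]
Using $hp\le2/15$, we obtain
\[
\|X-hY\|_F^2\le\|X\|_F^2+h\bigl(2.2\|b\|_w\|a-b\|_w-1.6\|b\|_w^2\bigr)\le\|X\|_F^2+h\|a-b\|_w^2 .
\]
By Fact~\ref{fact:U}(a) and \eqref{eq:Q}, $\|a-b\|_w^2\le9p\theta^2\|X\|_F^2$. Hence $\|X_{t+1}\|_F^2\le(1+2\theta^2)\|X_t\|_F^2$. As $\theta^2T=1/100$, every $t>t_0$ satisfies
\[
|\dot y_i^{(t)}|\le\|Q_t\|^2\|X_t\|_F\le\bigl(\tfrac{10}9\bigr)^2e^{1/100}\cdot\tfrac16\|\xi\|_{(t_0)}\le\|\xi\|_{(t_0)} .
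\]
For the last claim, $\sum_iw_i^{(t)}=\Tr N_t\le pn$ gives $\|\xi\|_{(t)}\le\sqrt n\|\xi\|_\infty$. Now sum over the rounds.
\end{proof}

\subsection{Complex weights cancel the moments of the sketching error}

\begin{lemma}\label{lem:c}
We have $\sum_lc_l=1$, $\sum_lc_l^j=0$ for $2\le j\le r$, and $|c_l|\le5/K$.
\end{lemma}

\begin{proof}
We have $\prod_a(1-z/z_a)=e^{-z}+O(z^{r+1})$. Taking logarithms and comparing coefficients gives $\sum_az_a^{-1}=1$ and $\sum_az_a^{-j}=0$ for $2\le j\le r$. For $|z|\le r/5$, the truncated series differs from $e^{-z}$ by at most
\[
\frac{|z|^{r+1}e^{|z|}}{(r+1)!}\le(e/5)^{r+1}e^{r/5}<e^{-r/5}\le|e^{-z}|,
\]
because $e^{7/5}<5$. Hence $|z_a|>r/5$ for every $a$.
\end{proof}

The constant $C$ in \eqref{eq:par} is large enough that $r\ge4$ and $r\nu\le e^r$.

\begin{lemma}\label{lem:sketch}
Fix $\hv^{(t)}=v^{(t)}(y)$ with $y\in\cP$. Let $\xi(g)\in\mathcal V_t$ be the error in round $t$ when the systems are solved exactly, viewed as a function of $g=(g_1,\dots,g_K)$. Then:
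\begin{enumerate}[label=(\alph*)]
\item $\E f(\xi(g))=0$ for every homogeneous complex polynomial $f$ of degree $1,\dots,r$.
\item The quantity $J(g):=\sup\{\|D\xi(g)u\|_{(t)}:u\in\R^{mK},\ \|u\|_2\le1\}$ satisfies $\|J\|_{L^{r^2}}\le\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The matrix $\widehat G:=G(\hv^{(t)})$ is complex symmetric, so $\E x_lx_l^\top=\widehat G^{-1}A^\top\widehat VA\widehat G^{-1}=\widehat G^{-1}$. Since $\sum_lc_l=1$, we may write $\xi=\sum_lc_lB_l$, where the vectors
\[
(B_l)_i:=\bigl(x_l^\top C_ix_l-\rho_i(\hv^{(t)})\bigr)/\rho_i^{(t)}
\]
are i.i.d., have mean zero, and have moments of all orders. Let $L$ be a complex linear form, and let $\kappa_j$ be the cumulants of $L(B_1)$, so $\kappa_1=0$. As formal power series in $z$,
\[
\sum_{j\ge0}\frac{z^j}{j!}\E L(\xi)^j=\exp\Bigl(\sum_{j\ge2}\frac{\kappa_jz^j}{j!}\sum_lc_l^j\Bigr)=1+O(z^{r+1}).
\]
Thus $\E L(\xi)^j=0$ for $1\le j\le r$. The $j$th powers of linear forms span the homogeneous polynomials of degree $j$.

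(b) Let $\Pi:=Q_tG_t^{-1/2}A^\top\widehat V^{1/2}$. Then $G_t^{1/2}x_l=\Pi g_l$, and $\|\Pi\|\le2$ by \eqref{eq:close} and \eqref{eq:Q}. For $u=(u_1,\dots,u_K)$,
\[
(D\xi(g)u)_i=2\sum_lc_l(\Pi g_l)^\top U_i\,\Pi u_l .
\]
Put $\chi_i^2:=\frac1K\sum_l\|U_i^{1/2}\Pi g_l\|_2^2$ and $\chi:=\max_i\chi_i$. By Cauchy--Schwarz and Lemma~\ref{lem:c},
\[
|(D\xi(g)u)_i|^2\le\frac{100\chi^2}K\sum_l(\Pi u_l)^*U_i(\Pi u_l).
\]
Since $U_i\preceq I$ and $\frac1p\sum_iw_iU_i\preceq I$, this gives $J\le20\chi/\sqrt K$.

Each $\chi_i^2$ is a nonnegative combination of squared standard Gaussians, with coefficients summing to $\|U_i^{1/2}\Pi\|_F^2\le4$. Minkowski's inequality gives $\|\chi_i\|_{L^{r^2}}\le2r$. Therefore $\|\chi\|_{L^{r^2}}\le2r\,k^{1/r^2}\le3r$.
\end{proof}

\subsection{From vanishing moments to a nonlinear bound}

We use the Maurey--Pisier inequality \cite[Theorem~2.2]{Pis86}, applied to real and imaginary parts. For a complex-valued polynomial $f$ of a real standard Gaussian vector $g$, and $s\ge1$, it gives
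\begin{equation}\label{eq:pisier}
\|f-\E f\|_{L^s}\le4\sqrt s\,\Bigl\|\sup_{\|u\|_2\le1}|Df(g)u|\Bigr\|_{L^s}.
\end{equation}

\begin{lemma}\label{lem:key}
Let $\|y\|_\infty\le\Delta/4$, and let $\xi(g)$ be as in Lemma~\ref{lem:sketch}. There is a random vector $d=d(g)\in\C^\nu$ with $\E d=0$ and $\|d_a\|_{L^r}\le5r\sigma$ for every coordinate $a$, such that with probability at least $1-e^{-r^2}$,
\[
\|d\|_\infty\le\Delta/4\qquad\text{and}\qquad\|\Psi(y+d)-\Psi(y)-\xi(g)\|_\infty\le e^{-r}.
\]
\end{lemma}

\begin{proof}
By the inverse function theorem, there is a holomorphic map $\Phi$, defined near $0\in\mathcal V_t$, with $\Phi(0)=0$ and
\[
\Psi(y+\Phi(\xi))=\Psi(y)+\xi .
\]
Write $\Phi=\sum_{j\ge1}\Phi_j$, with $\Phi_j$ a homogeneous polynomial map of degree $j$. The $\Phi_j$ are defined on all of $\mathcal V_t$, however small the domain of $\Phi$ is. For arbitrary $\xi\in\mathcal V_t$, set
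\[
P_\xi(z):=\sum_{j=1}^rz^j\Phi_j(\xi),\qquad Z(\xi):=\max_{1\le j\le r}\Bigl(\frac{4r\|\Phi_j(\xi)\|_\infty}\Delta\Bigr)^{1/j}.
\]
These definitions ensure that
\begin{equation}\label{eq:disc}
\|P_\xi(z)\|_\infty\le\Delta/4\quad\text{whenever }|z|Z(\xi)\le1 .
\end{equation}

We first bound the derivatives of the $\Phi_j$ in terms of $Z$. For $u\in\mathcal V_t$ and small $z$,
\[
\sum_{j\ge1}z^{j-1}D\Phi_j(\xi)u=D\Phi(z\xi)u=\Lambda(y+\Phi(z\xi))u .
\]
Also $\Phi(z\xi)=P_\xi(z)+O(z^{r+1})$. So for $j\le r$, the vector $D\Phi_j(\xi)u$ is the coefficient of $z^{j-1}$ in $\Lambda(y+P_\xi(z))u$. By \eqref{eq:disc} and Lemma~\ref{lem:frob}, this function is holomorphic and bounded by $\|u\|_{(t)}$ on the disc $|z|Z(\xi)\le1$. Cauchy's estimate gives
\[
\|D\Phi_j(\xi)u\|_\infty\le Z(\xi)^{j-1}\|u\|_{(t)}\qquad\text{for all }\xi,u\in\mathcal V_t,\ 1\le j\le r .
\]

Now substitute $\xi=\xi(g)$. Let $S:=r^2$ and $\zeta:=\|Z\|_{L^S}$, which is finite because $Z$ has polynomial growth in $g$. Each coordinate $\Phi_{j,a}(\xi(g))$ has mean zero by Lemma~\ref{lem:sketch}(a). By \eqref{eq:pisier}, the chain rule, and H\"older's inequality,
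\begin{equation}\label{eq:coef}
\|\Phi_{j,a}\|_{L^{S/j}}\le4r\,\|Z^{j-1}J\|_{L^{S/j}}\le4r\sigma\zeta^{j-1}.
\end{equation}
We feed this back into the definition of $Z$. Bounding the maximum over $j$ and $a$ by a sum,
\[
\zeta^S\le\sum_{j,a}\E\Bigl(\frac{4r|\Phi_{j,a}|}\Delta\Bigr)^{S/j}\le r\nu\max_{j\le r}\Bigl(\frac{16r^2\sigma}\Delta\,\zeta^{j-1}\Bigr)^{S/j}.
\]
If $\zeta>0$, take the maximizing $j$, raise both sides to the power $j/S$, and divide by $\zeta^{j-1}$. Using \eqref{eq:K}, we get
\[
\zeta\le(r\nu)^{1/r}\cdot\frac{16r^2\sigma}\Delta\le\frac e{25}\le e^{-2}.
\]

Set $d:=P_\xi(1)$, which has mean zero. Since $S/j\ge r$, \eqref{eq:coef} gives $\|d_a\|_{L^r}\le4r\sigma/(1-e^{-2})\le5r\sigma$. By Markov's inequality, $Z\le1/e$ with probability at least $1-e^{-S}$.

On this event, \eqref{eq:disc} shows that $\|d\|_\infty\le\Delta/4$ and that $z\mapsto\Psi(y+P_\xi(z))$ is holomorphic and bounded by $1$ on $|z|\le e$. Its Taylor polynomial of degree $r$ is $\Psi(y)+z\xi$, and its $j$th coefficient has norm at most $e^{-j}$. At $z=1$, the remainder is at most $\sum_{j>r}e^{-j}\le e^{-r}$.
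\end{proof}

\subsection{Real solves suffice}

\begin{lemma}\label{lem:impl}
Suppose $\hv^{(t)}=v^{(t)}(y)$ with $y\in\cP$. Round $t$ can be implemented with $O(rK)$ solves in one real matrix so that, with probability at least $1-e^{-r}$, its error satisfies $\|\xi^{(t)}-\xi(g)\|_\infty\le e^{-r}$. It suffices to know each $Kc_l$ to $O(r)$ bits.
\end{lemma}

\begin{proof}
Let $H:=G(\operatorname{Re}\hv^{(t)})$. By \eqref{eq:close}, $0.9G_t\preceq H\preceq1.1G_t$ and $\|H^{-1/2}\widehat GH^{-1/2}-I\|\le1/9$. To solve $\widehat Gx=b$, start at $\tilde x=0$. Repeatedly apply the solver for $H$ to the real and imaginary parts of $b-\widehat G\tilde x$, and add the result to $\tilde x$. Each step multiplies $\|\tilde x-x\|_H$ by at most $\frac19+\frac14\cdot\frac{10}9<\frac12$.

Recall that $\|x_l\|_{G_t}\le2\|g_l\|_2$. After $j$ steps,
\[
|\tilde x_l^\top C_i\tilde x_l-x_l^\top C_ix_l|/\rho_i^{(t)}\le\|\tilde x_l-x_l\|_{G_t}\|\tilde x_l+x_l\|_{G_t}=O(2^{-j})\|g_l\|_2^2 .
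\]
The total change in $\xi$ is therefore $O(2^{-j})\cdot\frac1K\sum_l\|g_l\|_2^2$. The same bound covers errors of size $2^{-j}$ in the $Kc_l$. By Markov's inequality, the average is at most $me^r$ with probability at least $1-e^{-r}$. Thus $j=O(r)$ suffices.
\end{proof}

The numbers $Kc_l=r/z_a$ depend only on $r$ and can be computed to this precision in time polynomial in $r$.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:time}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The quantities $T,\nu,\Gamma,1/\Delta$ are polynomially bounded in $mp/\eps$. So for $C$ large,
\[
2(T+1)\Gamma e^{-r}\le\Delta/8\qquad\text{and}\qquad(T+1)(\nu+2)e^{-r}\le\gamma .
\]
We construct points $Y_0=0,Y_1,\dots$ in $\cP$, where $Y_t$ is determined by the rounds before $t$ and satisfies
\[
\Psi(Y_t)=(\xi^{(0)},\dots,\xi^{(t-1)},0,\dots,0).
\]
Call $t$ \emph{active} if $Y_t$ has been constructed and $\|Y_t\|_\infty\le\Delta/4$.

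Suppose $t\le T$ is active. Then $\hv^{(t)}=v^{(t)}(Y_t)$ by Lemma~\ref{lem:system}(a). Condition on the past, and let $d_t$ be given by Lemma~\ref{lem:key} with $y=Y_t$. Outside an event of probability $2e^{-r}$, the conclusions of Lemmas~\ref{lem:key} and~\ref{lem:impl} both hold. In that case $\|Y_t+d_t\|_\infty\le\Delta/2$, and $\Psi(Y_t+d_t)$ is within $2e^{-r}$ of the required value of $\Psi(Y_{t+1})$. Lemma~\ref{lem:system}(b) then provides $Y_{t+1}$ with
\begin{equation}\label{eq:step}
\|Y_{t+1}-Y_t-d_t\|_\infty\le2\Gamma e^{-r}.
\end{equation}
Otherwise, the construction stops. If $t$ is not active, the construction also stops, and we set $d_t:=0$.

The $d_t$ are martingale differences. Burkholder's inequality \cite{Bur88} states that a complex martingale with differences $f_j$ satisfies $\|\sum_jf_j\|_{L^r}\le(r-1)\|(\sum_j|f_j|^2)^{1/2}\|_{L^r}$ for $r\ge2$. Together with Minkowski's inequality and \eqref{eq:K}, it gives, for every $t\le T$ and every coordinate $a$,
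\[
\Bigl\|\sum_{j\le t}d_{j,a}\Bigr\|_{L^r}\le r\sqrt{T+1}\cdot5r\sigma\le\Delta/80 .
\]
So this partial sum exceeds $\Delta/8$ in modulus with probability at most $10^{-r}$.

By a union bound, with probability at least $1-\gamma$, no active round fails and all partial sums have $\ell_\infty$ norm at most $\Delta/8$. On this event, summing \eqref{eq:step} shows by induction that every $t\le T+1$ is active. Lemma~\ref{lem:system}(a), applied to $Y_{T+1}$, shows that the output is an $\eps$-estimate.

Finally, $K=O(r^6T/\Delta^2)$, $\Delta^{-2}=O(p^2(T+\eps^{-2}))$, and $T=O(p^2r)$. The number of solves is
\[
O(rKT)=O\bigl((p^8+p^6\eps^{-2})r^{10}\bigr).
\]
Each round uses one real matrix. The remaining work is dominated by products with $A$ and $A^\top$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:time}]
For $H=A^\top DA$, a matrix $\widetilde H$ with $0.9H\preceq\widetilde H\preceq1.1H$ can be computed with high probability in time $\tO(\nnz(A)+n^\omega)$ \cite{CLM15}. We do this and invert $\widetilde H$ once per round. The map $b\mapsto\widetilde H^{-1}b$ is then a solve, and it costs $O(n^2)$. For a graph, $H$ is symmetric and diagonally dominant, and a solve takes time $\tO(m)$ with high probability \cite{ST14}. A union bound over the calls completes the proof.
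\end{proof}

\section{The effect of worst-case errors}

In this section $\alpha=\alpha(p)$, so $\beta\mu(\alpha)\le1$, with equality when $p\ge4$. Write $x^{\langle j\rangle}:=\operatorname{sgn}(x)|x|^j$, and extend this to symmetric matrices spectrally. The exponent $\alpha$ comes from the following inequality, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:scalar}
Let $s\ge2$, let $X$ be real symmetric, and let $U\succeq0$ have trace one. Then
\[
\Tr(UX)\Tr(UX^{\langle s-1\rangle})\ge-\mu(1/s)\Tr(U|X|^s).
\]
\end{lemma}

\subsection{Lewis weights are stable in a Schatten norm}

\begin{proof}[Proof of Theorem~\ref{thm:stab}(a)]
Scale block $i$ by $e^{\tau\delta_i}$, where $|\delta_i|\le\delta$ and $\tau\in[0,1]$. By \eqref{eq:opt}, the minimizer $M=M(\tau)$ and the weights satisfy
\[
M^{-1}=\sum_ie^{p\tau\delta_i}\Tr(C_iM)^\beta C_i,\qquad w_i=e^{p\tau\delta_i}\Tr(C_iM)^q .
\]
They are smooth in $\tau$, since $F$ has a positive definite Hessian. Put $U_i:=M^{1/2}C_iM^{1/2}/\Tr(C_iM)$ and $X:=M^{-1/2}\dot MM^{-1/2}$. Then $\sum_iw_iU_i=I$, and differentiation gives
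\begin{equation}\label{eq:der}
X+\beta\sum_iw_i\Tr(U_iX)U_i=-p\sum_iw_i\delta_iU_i,\qquad\frac{d}{d\tau}\log w_i=p\delta_i+q\Tr(U_iX).
\end{equation}
Let $a:=\alpha+(\frac12-\alpha)/\log(en)$ and $s:=1/a\ge2$. Convexity of $\sinh$ on $[0,\infty)$ gives $\mu(a)\le(\frac{1-2a}{1-2\alpha})^2\mu(\alpha)$. Hence $1-\beta\mu(a)\ge1/\log(en)$.

The right side of the matrix equation in \eqref{eq:der} has operator norm at most $p\delta$. Pair that equation with $X^{\langle s-1\rangle}$. Lemma~\ref{lem:scalar} and H\"older's inequality give
\[
(1-\beta\mu(a))\|X\|_s^s\le p\delta\,n^a\|X\|_s^{s-1}.
\]
Since $n^a\le\sqrt e\,n^\alpha$, we get $\|X\|\le\sqrt e\,p\delta\,n^\alpha\log(en)$. Insert this in the second equation of \eqref{eq:der} and integrate over $\tau$.
\end{proof}

\subsection{A layered matrix attains the exponent}

The example has layers of geometrically increasing size. A small perturbation of the last layer alternates in sign and grows as it travels to the first.

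\begin{proof}[Proof of Theorem~\ref{thm:stab}(b)]
All constants in this proof may depend on $p$, but not on the number of layers. Since $0<\alpha<1/2$, the supremum defining $\mu(\alpha)$ is attained at some $u>0$. Set
\[
b:=e^{4u},\qquad\pi:=\frac1{1+\sqrt b}=\frac{e^{-u}}{2\cosh u},\qquad\lambda:=b^{-\alpha}.
\]
For a large constant $W$, let $W_j:=Wb^j$, $\tilde n_j:=\pi W_j+(1-\pi)W_{j-1}$, and $n_j:=\lfloor\tilde n_j\rfloor+1$. Split the coordinates into layers $j=0,\dots,L$ of sizes $n_j$, so that $n=\Theta(b^L)$. Define
\[
S_j:=n_j-\pi W_j\mathbf 1_{j<L}-(1-\pi)W_{j-1}\mathbf 1_{j>0}>0 .
\]
The matrix $A$ has two kinds of rows:
\begin{itemize}
\item $(S_j/n_j)^{1/p}\,\mathbf e$, for each basis vector $\mathbf e$ in layer $j$;
\item $\bigl(W_j/(2n_jn_{j+1})\bigr)^{1/p}\bigl(\sqrt\pi\,\mathbf e\pm\sqrt{1-\pi}\,\mathbf e'\bigr)$, for both signs and all basis vectors $\mathbf e$ in layer $j<L$ and $\mathbf e'$ in layer $j+1$.
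\end{itemize}
Let $M=\bigoplus_j(1+x_j)I_{n_j}$ and $\varrho_j:=1+\pi x_j+(1-\pi)x_{j+1}$. The off-diagonal terms in \eqref{eq:opt} cancel between the two signs. So $M$ is the minimizer exactly when, for $0\le j\le L$,
\begin{equation}\label{eq:layer}
\frac{n_j}{1+x_j}=\pi W_j\varrho_j^\beta\mathbf 1_{j<L}+(1-\pi)W_{j-1}\varrho_{j-1}^\beta\mathbf 1_{j>0}+S_j(1+x_j)^\beta .
\end{equation}
The solution is $x=0$. We now construct a nonzero $x$ that satisfies every equation except the last.

For $0<j<L$, set $\varsigma_j:=S_j/\tilde n_j=O(b^{-j}/W)$. Since $\pi W_j/\tilde n_j=1-\pi$, equation \eqref{eq:layer} becomes
\[
\frac{1+\varsigma_j}{1+x_j}=(1-\pi)\varrho_j^\beta+\pi\varrho_{j-1}^\beta+\varsigma_j(1+x_j)^\beta .
\]
By the implicit function theorem, near zero this determines $(x_j,x_{j+1})$ as a smooth function of $z_j:=(x_{j-1},x_j)$ and $\varsigma_j$, which vanishes when $z_j=0$. At $\varsigma_j=0$, its linearization is the recurrence
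\[
x_j+\beta\bigl((1-\pi)^2x_{j+1}+2\pi(1-\pi)x_j+\pi^2x_{j-1}\bigr)=0 .
\]
One characteristic root is $-\lambda$, because
\[
\beta\bigl((1-\pi)\lambda^{1/2}-\pi\lambda^{-1/2}\bigr)^2=\beta\,\frac{\sinh^2((1-2\alpha)u)}{\cosh^2u}=1 .
\]
The product of the roots is $\pi^2/(1-\pi)^2=1/b$. So the other root is $-b^{\alpha-1}$, which has smaller modulus. In a norm adapted to the eigenvectors, there is thus a constant $C'$, independent of $W$, such that
\[
\|z_{j+1}\|\le(\lambda+C'\|z_j\|+C'\varsigma_j)\|z_j\|
\]
whenever $z_j$ and $\varsigma_j$ are small.

Fix $W$ so that all $\varsigma_j$ are small in this sense and $C'\varsigma_j\le(1-\lambda)/4$. The equation for $j=0$ determines $x_1$ as a continuous function of $x_0$, vanishing at zero and independent of $L$. Fix a constant $x_0>0$ so that $z_1$ is small and $C'\|z_1\|\le(1-\lambda)/4$. Then $\|z_j\|$ decays at least at rate $(1+\lambda)/2$. The sum $\sum_j(\|z_j\|+\varsigma_j)$ is therefore bounded, and the displayed inequality improves the decay to $\|z_j\|=O(\lambda^j)$.

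Since $S_L\ge\pi W_L=\Omega(n_L)$, the last equation holds after replacing $S_L$ by a suitable $S_L(1+O(\lambda^L))$, which is positive for large $L$. This rescales the rows of the first kind in layer $L$ by $1+O(\lambda^L)=1+O(n^{-\alpha})$. The rescaled matrix has minimizer $M$. By \eqref{eq:opt}, the weight of a row of the first kind in layer $0$ changes by the constant factor $(1+x_0)^q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:oracle}}

\begin{proof}[Proof of part (b)]
Let $A$ and $A'$ be the two matrices of Theorem~\ref{thm:stab}(b). For every positive diagonal $D$, the leverage scores of $DA$ and $DA'$ agree within factors $\exp(\pm4C_pn^{-\alpha})$. So an oracle may return the exact scores of $DA$ on both inputs, and the output then has the same distribution on both. If $(1+\eps_p)/(1-\eps_p)<e^{c_p}$, no vector is an $\eps_p$-estimate for both matrices.
\end{proof}

\begin{proof}[Proof of part (a)]
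Let $1/s:=\max\{\alpha,1/(2+\log n)\}$. Then $2\le s\le2+\log n$, $\beta\mu(1/s)\le1$, and $n^{1/s}\le en^\alpha$. Run the update in line~7 of Algorithm~\ref{alg}, taking $\hr_i^{(t)}$ to be the oracle's estimate of $\tau_{[i]}((\widehat V^{(t)})^{1/2}A)$ divided by $\hv_i^{(t)}$. Use the parameters
\[
\eta=\frac1{sp^4\ell},\qquad T=\Bigl\lceil\frac\ell\eta\Bigr\rceil=O(p^4\ell^3),\qquad\theta=\frac1{10p^2\ell},\qquad\Delta=\frac{\eps\theta}p .
\]
Sections~\ref{sec:exact} and~\ref{sec:system} apply. We claim that at real points of $\cP$,
\begin{equation}\label{eq:Gamma}
\|\Lambda\|_{\infty\to\infty}\le\Gamma'=O(p^2\ell\,n^\alpha).
\end{equation}

Take a real $\xi$ supported on round $t_0$. The matrices $X_t$ in \eqref{eq:lin} are real symmetric, and
\[
\|X_{t_0+1}\|_s\le n^{1/s}\|X_{t_0+1}\|=O(\eta p^2n^\alpha)\|\xi\|_\infty .
\]
Fix $t>t_0$, write $X=X_t$ and $N=N_t$, and set
\[
Y:=\beta\sum_iw_i\Tr(U_iX)U_i+\tfrac12(NX+XN).
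\]
By Fact~\ref{fact:U}(b), $\|Y\|_s\le p^2\|X\|_s$. The matrix $R_t$ is an orthogonal matrix times $(I+\eta'N)^{-1/2}$, and the latter equals $I-\eta'N/2$ up to an error of operator norm $O(\eta^2p^2)$. Expanding \eqref{eq:lin} and using \eqref{eq:Q} and Fact~\ref{fact:U}(b), we get
\[
\|X_{t+1}\|_s\le\|X-\eta'Y\|_s+O(\eta^2p^3+\eta p^2\theta)\|X\|_s .
\]
Lemma~\ref{lem:scalar} gives $\Tr(YX^{\langle s-1\rangle})\ge(1-\beta\mu(1/s))\Tr(N|X|^s)\ge0$. By convexity of the norm, $\|X+\eta'Y\|_s\ge\|X\|_s$. The Ball--Carlen--Lieb inequality \cite{BCL94} states that, for $s\ge2$,
\[
\|X+E\|_s^2+\|X-E\|_s^2\le2\|X\|_s^2+2(s-1)\|E\|_s^2 .
\]
With $E=\eta'Y$, it yields $\|X-\eta'Y\|_s^2\le(1+O(s\eta^2p^4))\|X\|_s^2$. Altogether, $\|X_{t+1}\|_s\le(1+O(1/T))\|X_t\|_s$. Hence $|\dot y_i^{(t)}|=O(\eta p^2n^\alpha)\|\xi\|_\infty$ for all $t>t_0$. Summing over $t_0$ proves \eqref{eq:Gamma}.

Choose $c$ so that $3\delta\Gamma'<\Delta$, and suppose the errors before round $t$ have $\ell_\infty$ norm at most $3\delta$. Lemma~\ref{lem:system}(b), applied at $0$, gives $y\in\cP$ with $\Psi(y)=(\xi^{(0)},\dots,\xi^{(t-1)},0,\dots,0)$. By Lemma~\ref{lem:system}(a) and \eqref{eq:Q}, $\rho_i(\hv^{(t)})\le\frac{10}9\rho_i^{(t)}$. So $\|\xi^{(t)}\|_\infty\le\frac{10}9(e^\delta-1)\le3\delta$ as well. By induction, Lemma~\ref{lem:system}(a) applies with $t=T+1$, and $(\hr^{(T)})^q$ is an $\eps$-estimate.
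\end{proof}

\appendix
\section{Omitted proofs of supporting lemmas}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:U}]
Cauchy--Schwarz gives $|\Tr(U_iX)|^2\le\Tr(U_iXX^*)$. Summing with weights $w_i$ proves the first bound in (a), and the second is its adjoint.

For (b), let $s'$ be conjugate to $s$ and let $Y$ be symmetric. Jensen's inequality gives $|\Tr(U_iX)|^s\le\Tr(U_i|X|^s)$, and likewise for $Y$ and $s'$. By H\"older's inequality,
\[
\sum_iw_i|\Tr(U_iX)|\,|\Tr(U_iY)|\le p\|X\|_s\|Y\|_{s'} .
\]
The claim follows by duality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
Let $f_i^{(t)}:=(\rho_i^{(t)})^\beta/v_i^{(t)}$. We show that $f_i^{(t)}\le p$, which implies $N_t\preceq pI$. Initially $\rho_i^{(0)}=\tau_{[i]}(A)/n\le1$, so $f_i^{(0)}\le1$. Since $G_{t+1}\succeq(1-\eta)G_t$, we have $\rho_i^{(t+1)}\le\rho_i^{(t)}/(1-\eta)$. Also $(1-\eta)^{-\beta}\le e^h\le1+2\beta\eta$. Hence, if $f_i^{(t)}\le p$,
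\[
f_i^{(t+1)}\le\frac{(1+2\beta\eta)f_i^{(t)}}{1-\eta+\eta f_i^{(t)}}\le\frac{(1+(p-2)\eta)\,p}{1+(p-1)\eta}\le p .
\]

Let $\mathcal D$ and $\mathcal D_F$ be the Bregman divergences of $-\log\det$ and $F$. The second term of $F$ is convex, so $\mathcal D_F\ge\mathcal D$. Write $M=G_t^{-1}$ and $M^+=G_{t+1}^{-1}=M^{1/2}(I+E)M^{1/2}$. Then $I+E=((1-\eta)I+\eta N_t)^{-1}$, so $\|E\|\le\eta p\le1/(4p)$. We use the scalar bounds
\[
(1+x)^q-1-qx\le q\beta x^2\quad(|x|\le\tfrac1{4p}),\qquad x-\log(1+x)\ge x^2/3\quad(|x|\le\tfrac12).
\]
Together with Fact~\ref{fact:U}(a), they give
\[
(\mathcal D_F-\mathcal D)(M^+,M)\le\beta\sum_iw_i\Tr(U_iE)^2\le\beta p\|E\|_F^2\le3\beta p\,\mathcal D(M^+,M).
\]
Thus $\eta\mathcal D_F(M^+,M)\le\mathcal D(M^+,M)$. The update is $G_{t+1}-G_t=\eta\nabla F(M)$, so the three-point identity gives
\begin{align*}
\mathcal D(\Mbar,M^+)-\mathcal D(\Mbar,M)+\mathcal D(M^+,M)&=\eta\Tr\bigl(\nabla F(M)(\Mbar-M^+)\bigr)\\
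&=\eta\bigl(F(\Mbar)-F(M^+)-\mathcal D_F(\Mbar,M)+\mathcal D_F(M^+,M)\bigr).
\end{align*}
Since $F(\Mbar)\le F(M^+)$, we conclude that $\mathcal D(\Mbar,M^+)\le(1-\eta)\mathcal D(\Mbar,M)$.

By \eqref{eq:opt}, $\Mbar^{-1}\preceq nA^\top A=G_0$. Therefore
\[
\mathcal D(\Mbar,G_0^{-1})\le\Tr(G_0\Mbar)=n\sum_i\wbar_i^{1/q}\le n(k+n)\le2m^2 .
\]
With $a:=\eps/(4p)$, it follows that $\mathcal D(\Mbar,G_T^{-1})\le2m^2e^{-\ell}\le a^2/3$. So all eigenvalues of $G_T\Mbar$ lie in $[1-a,1+a]$, and $\rho_i^{(T)}/\wbar_i^{1/q}$ lies between $1/(1+a)$ and $1/(1-a)$. For $\hr$ as in the statement,
\[
\bigl|\log(|\hr_i|^q/\wbar_i)\bigr|\le q\log\frac{1+a}{1-a}\le3qa=\frac{3\eps}8 ,
\]
which proves the second claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
In an eigenbasis of $X$, the diagonal of $U$ is a probability distribution on the eigenvalues. So it suffices to prove
\[
-\E[X]\,\E[X^{\langle s-1\rangle}]\le\mu(1/s)\,\E|X|^s
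\]
for a finitely supported real random variable $X$. This is trivial unless the two expectations have opposite signs. We may thus assume that $s>2$ and $\E X<0<\E X^{\langle s-1\rangle}$.

We first reduce to two values. Let $X_\pm$ be the positive and negative parts. Choose $a,\pi>0$ with $\pi a=\E X_+$ and $\pi a^s=\E X_+^s$. H\"older's inequality gives $\pi\le\Pr[X>0]<1$ and $\E X_+^{s-1}\le\pi a^{s-1}$. Put $b:=\E X_-/(1-\pi)$. Since $\Pr[X<0]\le1-\pi$, H\"older's inequality also gives $\E X_-^j\ge(1-\pi)b^j$ for $j\ge1$.

Replace $X$ by the variable equal to $a$ with probability $\pi$ and to $-b$ otherwise. This preserves $\E X$, does not decrease $\E X^{\langle s-1\rangle}$, and does not increase $\E|X|^s$.

Let $\lambda:=b/a$ and $x:=\pi/(1-\pi)$. The sign conditions say that $\lambda^{s-1}<x<\lambda$, so $\lambda<1$. With $z:=x+\lambda^s/x\ge2\lambda^{s/2}$,
\[
\frac{-\E[X]\,\E[X^{\langle s-1\rangle}]}{\E|X|^s}=\frac{(\lambda-x)(x-\lambda^{s-1})}{(1+x)(x+\lambda^s)}=\frac{\lambda+\lambda^{s-1}-z}{1+\lambda^s+z}\le\left(\frac{\lambda^{1/2}-\lambda^{(s-1)/2}}{1+\lambda^{s/2}}\right)^2 .
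\]
Substituting $\lambda^{s/2}=e^{-2u}$ turns the right side into $\sinh^2((1-2/s)u)/\cosh^2u$, which is at most $\mu(1/s)$.
\end{proof}

\end{document}
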